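\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}{Lemma}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\cN}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\mindex}{\operatorname{index}}

\title[Harmonic frames and Betti numbers]{Harmonic frames and the Betti numbers of minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the Jacobi operator of a closed two-sided immersed minimal hypersurface with its first Betti number, using test functions built from harmonic forms alone. In every manifold of non-negative sectional curvature, we obtain the linear inequality conjectured by Schoen and Marques--Neves after multiplying the term $|A|^2$ of the Jacobi operator by an arbitrary factor $\delta>1$. The constant is explicit and depends only on $\delta$ and the dimension. We also show that the conjecture is false for immersions. In each dimension at least four there is a fixed closed manifold of positive Ricci curvature containing immersed minimal hypersurfaces of Morse index one and arbitrarily large first Betti number.
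\end{abstract}

\maketitle

\section{Introduction}

Variational methods produce many closed minimal hypersurfaces and usually control their Morse index. They say much less about their topology. When the ambient curvature is positive, one expects each independent cycle to cost a definite amount of instability, so that information of the first kind can be converted into information of the second. The precise prediction is the following.

\begin{conj}[Schoen, Marques--Neves \cite{Mar,Nev}]
For every closed manifold $(\cN^{n+1},g)$ of positive Ricci curvature there is $C>0$ such that $\mindex(M)\geq C\,b_1(M)$ for all closed embedded minimal hypersurfaces $M^n$ of $\cN^{n+1}$.
\end{conj}

Inequalities of this form were proved by Ros \cite{Ros} in flat three-tori and by Savo \cite{Sav} in round spheres. Ambrozio, Carlotto and Sharp \cite{ACS} turned their arguments into a general criterion, and verified it for the compact rank one symmetric spaces and several other manifolds. Further symmetric and isoparametric examples were treated in \cite{MR,GMR,KK}, and Euclidean counterparts in \cite{Li,CG}. In these works a harmonic one-form is converted into test functions by means of a frame supplied by the ambient space. The frame has an energy, which must be paid for by the ambient curvature. This is what restricts the method to special metrics. By a different route, Song \cite{Son} bounded the Betti numbers linearly by the index in ambient dimension at most seven, with a constant depending on the area.

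For surfaces, Caniato \cite{Can} recently proved that the genus is at most eight times the index in any three-manifold of positive Ricci curvature. His theorem holds for all closed orientable two-sided immersions, and its constant is universal. For $n\geq3$, M\'aximo, Reiser and Semola \cite{MRS} showed that positive Ricci curvature does not give a universal constant, by means of examples in a varying sequence of ambient manifolds.

This article addresses the two questions that these results suggest in higher dimensions. Under which curvature condition is there a bound with a universal constant? And does the conjecture extend to immersions, as the theorems of \cite{ACS} and \cite{Can} do in the two-sided case?

Let $M^n$ be a closed, connected, two-sided immersed minimal hypersurface, with unit normal $N$ and second fundamental form $A$. For $\delta>0$ we write $\mindex_\delta(M)$ for the index of the quadratic form
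\[
\int_M |\nabla\phi|^2-\big(\delta|A|^2+Ric^{\cN}(N,N)\big)\phi^2\,dM,
\]
so that $\mindex_1(M)$ is the Morse index. We order the principal curvatures so that $|k_1|\geq|k_2|\geq\dots\geq|k_n|$, and set $k_3=0$ if $n=2$.

\begin{thmA}
Let $(\cN^{n+1},g)$ be any Riemannian manifold of non-negative sectional curvature. Let $M^n$ be a closed, connected, two-sided immersed minimal hypersurface that is not totally geodesic.
\begin{enumerate}
\item[(i)] For every $\delta>1$,
\[
\mindex_\delta(M)\geq\frac{\delta-1}{n\delta}\,b_1(M).
\]
\item[(ii)] If $Ric^{\cN}\geq\kappa g$, the negative eigenvalues $\lambda_a$ of the Jacobi operator satisfy
\[
\sum_a|\lambda_a|\geq\frac{\kappa}{n}\,b_1(M).
\]
\item[(iii)] If $|A|^2\leq\Lambda\big(k_3^2+Ric^{\cN}(N,N)\big)$ on $M$ for some $\Lambda\geq0$, then
\[
\mindex(M)\geq\frac{c_n}{n(1+\Lambda)}\,b_1(M),
\]
where $c_n>0$ depends only on $n$.
\end{enumerate}
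\end{thmA}

The totally geodesic case is classical: $M$ then has non-negative curvature, and $b_1(M)\leq n$ by Bochner's theorem. Theorem A requires no symmetry of the ambient metric, no upper bound on its curvature and no lower bound on its injectivity radius. It also involves no area bound and no restriction on the dimension.

\emph{We have not been able to reach the endpoint $\delta=1$ in part (i), so we do not prove the conjecture itself.} Parts (ii) and (iii) are what our method gives for the unmodified Jacobi operator. Part (iii) locates the remaining difficulty at points of large curvature where $M$ resembles the product of a minimal surface and a flat factor.

Our second result shows that the sectional curvature in Theorem A cannot be replaced by the Ricci curvature, even if the constant is allowed to depend on the ambient metric.

\begin{thmB}
For every $n\geq3$ there are a closed manifold $(\cN^{n+1},g)$ of positive Ricci curvature and a sequence of closed, connected, two-sided, totally geodesic immersed hypersurfaces $M_j^n$ of $\cN^{n+1}$, each of Morse index one and nullity zero, such that $b_1(M_j)\to\infty$.
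\end{thmB}

Hence the immersed version of the conjecture fails in every ambient dimension at least four, whereas it holds for orientable two-sided surfaces by \cite{Can}. Any proof of the conjecture for $n\geq3$ must use embeddedness. In particular, the spectral estimate of \cite[Section 4]{ACS}, which is valid for immersions, cannot yield the conjecture on these manifolds for any choice of isometric embedding in Euclidean space.

The idea behind Theorem A is to let the harmonic forms provide their own frame. Given a basis $\omega_1,\dots,\omega_b$ of harmonic one-forms, our test functions are the entries of the square root of the Gram matrix $\langle\omega_i,\omega_j\rangle$. Its energy is controlled by the Bochner formula together with Berger's identity for symmetric tensors. On a minimal hypersurface, the terms involving $A$ then combine into a sum of squares. The same test functions give estimates for the higher Betti numbers and for harmonic spinors (Theorems \ref{thm:higher} and \ref{thm:spin}).

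Matrix-valued test functions go back to Bourguignon, Li and Yau \cite{BLY}. The observation that, after balancing, each negative direction can absorb only a small share of such a function is due to Caniato \cite{Can}, who applied it to holomorphic curves in projective space. Other comparisons between bundle and scalar eigenvalue counts, based on semigroup domination, can be found in \cite{Fra}. For Theorem B we combine the surgery of Sha and Yang \cite{SY} with a deformation of the metric near a hypersurface, in the spirit of \cite{MRS,BH}, and then pass to expanding covers.

\section{Basic material}

Throughout, $M^n$ is closed and connected, $n\geq2$, and integrals are taken with respect to the Riemannian density. The norm of a matrix or tensor is always the Hilbert--Schmidt norm.

\subsection{The Morse index}
For a continuous function $V$ on $M$, let $\ind(V)$ be the largest dimension of a subspace of $W^{1,2}(M)$ on which $\int_M|\nabla\phi|^2-V\phi^2$ is negative definite. This number is non-decreasing in $V$. The second variation of a two-sided minimal immersion is
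\[
Q(\phi,\phi)=\int_M|\nabla\phi|^2-\big(|A|^2+Ric^{\cN}(N,N)\big)\phi^2,
\]
and $\mindex_\delta(M)=\ind\big(\delta|A|^2+Ric^{\cN}(N,N)\big)$.

Given an orthonormal basis $\{e_k\}$ of $T_xM$, we write $K^M_{kl}$ and $K^{\cN}_{kl}$ for the intrinsic and ambient sectional curvatures of the plane spanned by $e_k$ and $e_l$. The Gauss equation reads
\begin{equation}\label{eq:gauss}
K^M_{kl}=K^{\cN}_{kl}+A_{kk}A_{ll}-A_{kl}^2 .
\end{equation}

\subsection{Harmonic forms and symmetric tensors}
The space of harmonic one-forms on $M$ has dimension $b_1(M)$, and each of its elements satisfies
\begin{equation}\label{eq:bochner}
\int_M|\nabla\omega|^2=-\int_M Ric^M(\omega^\sharp,\omega^\sharp).
\end{equation}
We also need an inequality for symmetric two-tensors (see \cite{BE}).

\begin{lemm}\label{lem:berger}
Let $T$ be a symmetric two-tensor of class $W^{1,2}$ on $M$, with eigenvalues $\sigma_k$ and orthonormal eigenvectors $e_k$. Then
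\[
\int_M|\nabla T|^2\geq-\int_M\sum_{k<l}K^M_{kl}(\sigma_k-\sigma_l)^2 .
\]
\end{lemm}

\begin{proof}
With summation over repeated indices and the convention $Rm_{klkl}=K^M_{kl}$, the integrand on the right is
\[
\mathcal K(T)=Ric_{jm}T_{ij}T_{im}-Rm_{ikjm}T_{ij}T_{km}.
\]
This is a quadratic form in $T$ with smooth coefficients, so by density we may assume that $T$ is smooth. Integrating by parts twice and commuting derivatives, we get
\[
\int_M\nabla_kT_{ij}\nabla_jT_{ik}=-\int_MT_{ij}\nabla_k\nabla_jT_{ik}=\int_M|\operatorname{div}T|^2-\int_M\mathcal K(T).
\]
The left-hand side is at most $\int_M|\nabla T|^2$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The absolute value of a matrix}
For a real symmetric matrix $X$, let $\mathrm{abs}(X)=(X^2)^{1/2}$. The following fact underlies the inequalities of Araki--Yamagami \cite{AY} and Kittaneh \cite{Kit}.

\begin{lemm}\label{lem:abs}
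If $X,Y$ are symmetric, then $|\mathrm{abs}(X)-\mathrm{abs}(Y)|\leq|X-Y|$.
\end{lemm}

\begin{proof}
Let $\{u_i\}$ and $\{v_j\}$ be orthonormal eigenbases of $X$ and $Y$, with eigenvalues $x_i$ and $y_j$. For any function $f$,
\[
|f(X)-f(Y)|^2=\sum_{i,j}\big(f(x_i)-f(y_j)\big)^2\langle u_i,v_j\rangle^2 .
\]
Now compare $f(t)=|t|$ with $f(t)=t$.
\end{proof}

\section{The computations}

\subsection{The test functions}\label{subs:test}
Let $E$ be a real vector bundle of rank $r$ over $M$, with a metric and a compatible connection, and let $s_1,\dots,s_b$ be smooth sections. They define a bundle map
\[
W:E\to\R^b,\qquad W(e)=\big(\langle s_1,e\rangle,\dots,\langle s_b,e\rangle\big).
\]
We set
\[
T=(W^*W)^{1/2},\qquad \Psi=(WW^*)^{1/2}.
\]
Thus $T$ is a non-negative symmetric endomorphism of $E$. The $b\times b$ matrix $\Psi$ is the square root of the Gram matrix $\langle s_i,s_j\rangle$, and its entries $\Psi_{ij}$ are ordinary functions on $M$. Clearly
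\[
|\Psi|^2=|T|^2=\sum_i|s_i|^2 .
\]

\begin{prop}\label{prop:frame}
The fields $T$ and $\Psi$ are Lipschitz, and almost everywhere
\begin{equation}\label{eq:kit}
|\nabla\Psi|^2+|\nabla T|^2\leq2\sum_i|\nabla s_i|^2 .
\end{equation}
Suppose moreover that $V\geq0$ is continuous and $\int_MV\langle s_i,s_j\rangle=\delta_{ij}$. Then, for every $\varphi\in L^2(M)$,
\begin{equation}\label{eq:bessel}
\sum_{i,j}\Big(\int_MV\,\Psi_{ij}\,\varphi\Big)^2\leq r\int_MV\varphi^2 .
\end{equation}
\end{prop}

\begin{proof}
On $E\oplus\R^b$ consider the symmetric endomorphism
\[
Z=\begin{pmatrix}0&W^*\\ W&0\end{pmatrix},\qquad\text{for which}\qquad \mathrm{abs}(Z)=\begin{pmatrix}T&0\\0&\Psi\end{pmatrix}.
\]
In a local orthonormal frame $Z$ is a smooth matrix-valued function, so $\mathrm{abs}(Z)$ is Lipschitz by Lemma \ref{lem:abs}. At a point where $\mathrm{abs}(Z)$ is differentiable, choose an orthonormal frame whose connection form vanishes at that point. Applying Lemma \ref{lem:abs} to difference quotients gives $|\nabla\,\mathrm{abs}(Z)|^2\leq|\nabla Z|^2=2|\nabla W|^2$, which is \eqref{eq:kit}.

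Next, let $W=UT$ be the polar decomposition. The partial isometry $U=\lim_{\varepsilon\downarrow0}W(T+\varepsilon)^{-1}$ is measurable, and $\Psi=UTU^*=WU^*$. Let $\{\theta_j\}$ be the standard basis of $\R^b$ and put $\eta_j=U^*\theta_j$. These sections play the role of a frame, since
\[
\Psi_{ij}=\langle s_i,\eta_j\rangle,\qquad\sum_j|\eta_j|^2=\operatorname{rank}W\leq r .
\]
For each $j$, Bessel's inequality for the orthonormal system $\{s_i\}$ gives
\[
\sum_i\Big(\int_MV\langle s_i,\varphi\,\eta_j\rangle\Big)^2\leq\int_MV\varphi^2|\eta_j|^2 .
\]
Summing over $j$ yields \eqref{eq:bessel}.
\end{proof}

\subsection{Harmonic one-forms}
For one-forms, the term $|\nabla T|^2$ in \eqref{eq:kit} can be put to use. Identify $T^*M$ with $TM$ and let the sections be harmonic one-forms $\omega_1,\dots,\omega_b$, so that $T^2=\sum_i\omega_i\otimes\omega_i$. At each point, let $\{e_k\}$ be an orthonormal eigenbasis of $T$, with eigenvalues $\sigma_k\geq0$.

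\begin{prop}\label{prop:intrinsic}
On any closed Riemannian manifold,
\begin{equation}\label{eq:intrinsic}
\int_M|\nabla\Psi|^2\leq-\int_M\sum_{k<l}K^M_{kl}(\sigma_k+\sigma_l)^2 .
\end{equation}
\end{prop}

\begin{proof}
Summing \eqref{eq:bochner} over the forms, we find
\[
\int_M\sum_i|\nabla\omega_i|^2=-\int_M\sum_kRic^M(e_k,e_k)\,\sigma_k^2=-\int_M\sum_{k<l}K^M_{kl}(\sigma_k^2+\sigma_l^2).
\]
By \eqref{eq:kit} and Lemma \ref{lem:berger},
\[
\int_M|\nabla\Psi|^2\leq-\int_M\sum_{k<l}K^M_{kl}\big[2(\sigma_k^2+\sigma_l^2)-(\sigma_k-\sigma_l)^2\big],
\]
and the bracket equals $(\sigma_k+\sigma_l)^2$.
\end{proof}

\subsection{Minimal hypersurfaces}
The weights $(\sigma_k+\sigma_l)^2$ fit the Gauss equation exactly.

\begin{prop}\label{prop:main}
If $M^n$ is a closed minimal immersion in $(\cN^{n+1},g)$, then
\begin{equation}\label{eq:main}
\int_M|\nabla\Psi|^2\leq\int_M\Big[\,|A|^2|\Psi|^2-\mathcal A-\sum_{k<l}K^{\cN}_{kl}(\sigma_k+\sigma_l)^2\Big],
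\end{equation}
where
\begin{equation}\label{eq:squares}
\mathcal A=\sum_{k<l}(\sigma_kA_{ll}+\sigma_lA_{kk})^2+\sum_{k<l}A_{kl}^2\Big[(\sigma_k-\sigma_l)^2+2\sum_{m\neq k,l}\sigma_m^2\Big]\geq0 .
\end{equation}
\end{prop}

\begin{proof}
In view of \eqref{eq:gauss}, \eqref{eq:intrinsic} and $|\Psi|^2=\sum_m\sigma_m^2$, it suffices to show that
\[
|A|^2\sum_m\sigma_m^2+\sum_{k<l}(\sigma_k+\sigma_l)^2(A_{kk}A_{ll}-A_{kl}^2)=\mathcal A .
\]
For $k<l$, the coefficient of $A_{kl}^2$ on the left is $2\sum_m\sigma_m^2-(\sigma_k+\sigma_l)^2$, which agrees with \eqref{eq:squares}. For the diagonal entries, minimality gives
\[
\sum_{k<l}(\sigma_k^2+\sigma_l^2)A_{kk}A_{ll}=\sum_k\sigma_k^2A_{kk}\sum_{l\neq k}A_{ll}=-\sum_k\sigma_k^2A_{kk}^2 .
\]
Their total contribution is therefore
\[
\sum_{k\neq l}\sigma_k^2A_{ll}^2+2\sum_{k<l}\sigma_k\sigma_lA_{kk}A_{ll}=\sum_{k<l}(\sigma_kA_{ll}+\sigma_lA_{kk})^2 .\qedhere
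\]
\end{proof}

\section{How the method works}

The function $\Psi$ takes values in non-negative matrices, so it cannot be orthogonal to the first eigenfunction of a Schr\"odinger operator. Inequality \eqref{eq:bessel} replaces orthogonality. It says that each eigenfunction carries at most $r$ units of the total weighted mass of $\Psi$, which equals $b$.

\begin{prop}\label{prop:count}
Let $V\geq0$ be continuous and not identically zero. In the setting of Subsection \ref{subs:test}, assume that
\[
\int_MV\langle s_i,s_j\rangle=\delta_{ij}\qquad\text{and}\qquad\int_M|\nabla\Psi|^2\leq\theta\,b .
\]
Then, for every $\delta>0$,
\[
\ind(\delta V)\geq\frac1r\Big(1-\frac\theta\delta\Big)b .
\]
\end{prop}

\begin{proof}
Since $M$ is connected, $\int_M|\nabla\phi|^2+V\phi^2$ is the square of an equivalent norm on $W^{1,2}(M)$, with respect to which the form $\int_MV\phi^2$ is compact. Let $I=\ind(\delta V)$. By the spectral theorem there are solutions $\varphi_1,\dots,\varphi_I$ of $-\Delta\varphi_a=\mu_aV\varphi_a$, with $0\leq\mu_a<\delta$, that are orthonormal with respect to the weight $V$ and have the following property: $\int_M|\nabla\phi|^2\geq\delta\int_MV\phi^2$ whenever $\int_MV\phi\varphi_a=0$ for all $a$.

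Subtracting from an arbitrary $\phi$ its projection onto the span of the $\varphi_a$, we obtain
\[
\int_M|\nabla\phi|^2\geq\delta\Big[\int_MV\phi^2-\sum_{a=1}^I\Big(\int_MV\phi\,\varphi_a\Big)^2\Big].
\]
Take $\phi=\Psi_{ij}$ and sum over $i,j$. Since $\int_MV|\Psi|^2=b$, inequality \eqref{eq:bessel} gives $\theta b\geq\delta(b-rI)$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $b=b_1(M)$, which we may assume positive. By \eqref{eq:gauss} and minimality, $Ric^M\geq-|A|^2$. If a harmonic form satisfies $\int_M|A|^2|\omega|^2=0$, it is therefore parallel by \eqref{eq:bochner}. Its length is then constant, and it vanishes because $A\not\equiv0$. Hence, for every continuous weight $V\geq|A|^2$, there is a basis of harmonic one-forms that is orthonormal with respect to $V$. For any basis, Proposition \ref{prop:main} and the curvature assumption give
\begin{equation}\label{eq:key}
\int_M|\nabla\Psi|^2\leq\int_M|A|^2|\Psi|^2-\mathcal A .
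\end{equation}

(i) Take $V=|A|^2$. By \eqref{eq:key}, Proposition \ref{prop:count} applies with $r=n$ and $\theta=1$. Since $Ric^{\cN}\geq0$,
\[
\mindex_\delta(M)\geq\ind(\delta|A|^2)\geq\frac1n\Big(1-\frac1\delta\Big)b .
\]

(ii) Take a basis that is orthonormal in $L^2(M)$. Then \eqref{eq:key} gives
\[
\sum_{i,j}Q(\Psi_{ij},\Psi_{ij})\leq-\int_MRic^{\cN}(N,N)|\Psi|^2\leq-\kappa b .
\]
Let $\varphi_a$ be $L^2$-orthonormal eigenfunctions for the negative eigenvalues $\lambda_a$. Every $\phi$ satisfies $Q(\phi,\phi)\geq\sum_a\lambda_a(\int_M\phi\varphi_a)^2$. By \eqref{eq:bessel} with $V=1$, the left-hand side above is thus at least $-n\sum_a|\lambda_a|$.

(iii) Take $V=|A|^2+Ric^{\cN}(N,N)$. Lemma \ref{lem:third} in the Appendix gives $\mathcal A\geq c_nk_3^2|\Psi|^2$, with $0<c_n\leq1$. By hypothesis $V\leq(1+\Lambda)\big(k_3^2+Ric^{\cN}(N,N)\big)$, so \eqref{eq:key} yields
\[
\int_M|\nabla\Psi|^2\leq\int_M\big(V-Ric^{\cN}(N,N)-c_nk_3^2\big)|\Psi|^2\leq\Big(1-\frac{c_n}{1+\Lambda}\Big)b .
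\]
Now apply Proposition \ref{prop:count} with $\delta=1$.
\end{proof}

Discarding the term $|\nabla T|^2$, we obtain a counting version of Kato's inequality, valid for any bundle.

\begin{prop}\label{prop:kato}
Let $V\geq0$ be continuous and not identically zero. Let $\mathcal V$ be a finite-dimensional space of smooth sections of $E$ such that $\int_M|\nabla s|^2\leq\gamma\int_MV|s|^2$ for all $s\in\mathcal V$. Then, for every $\delta>0$,
\[
\ind(\delta V)\geq\frac1r\Big(1-\frac{2\gamma}{\delta}\Big)\dim\mathcal V .
\]
\end{prop}

\begin{proof}
If $s\in\mathcal V$ and $\int_MV|s|^2=0$, then $s$ is parallel and hence zero. So $\mathcal V$ has a basis that is orthonormal with respect to $V$. By \eqref{eq:kit}, Proposition \ref{prop:count} applies with $\theta=2\gamma$.
\end{proof}

\section{Some applications}

\subsection{Higher Betti numbers}
It is suggested in \cite{ACS} that the index should also control the higher Betti numbers. With a larger value of $\delta$, we obtain a universal bound of this kind in every dimension.

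\begin{thm}\label{thm:higher}
Let $(\cN^{n+1},g)$ have non-negative curvature operator, and let $M^n$ be as in Theorem A. Then, for $0\leq p\leq n$ and $\delta>0$,
\[
\mindex_\delta(M)\geq\binom np^{-1}\Big(1-\frac{2p(n-p)}{n\delta}\Big)b_p(M).
\]
In particular, $\sum_pb_p(M)\leq2^{n+1}\mindex_n(M)$.
\end{thm}

\begin{proof}
The curvature term in the Weitzenb\"ock formula for $p$-forms is linear in the curvature tensor of $M$. By the Gauss equation it is the sum of two terms. The first comes from the restriction of $Rm^{\cN}$ to $TM$, and is non-negative by the theorem of Gallot and Meyer \cite{GM}. The second is diagonal in a principal frame. Its eigenvalue on the basic form indexed by a $p$-element set $I$ is
\[
\sum_{i\in I,\ j\notin I}k_ik_j=-\Big(\sum_{i\in I}k_i\Big)^2\geq-\frac{p(n-p)}{n}|A|^2,
\]
where we used $\sum_ik_i=0$ and the Cauchy--Schwarz inequality. Apply Proposition \ref{prop:kato} to the harmonic $p$-forms, with $V=|A|^2$ and $\gamma=p(n-p)/n$. For the last assertion, note that $2p(n-p)\leq n^2/2$ and sum over $p$.
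\end{proof}

\subsection{Harmonic spinors}
For spinors there is room to absorb the factor two in Proposition \ref{prop:kato}. We then obtain a bound for the Morse index itself, assuming only non-negative Ricci curvature.

\begin{thm}\label{thm:spin}
Let $Ric^{\cN}\geq0$, and let $M^n$ be a closed, connected, two-sided immersed minimal hypersurface that is spin and unstable. Let $D_F$ be its Dirac operator twisted by a flat unitary bundle $F$. Then
\[
\dim_{\mathbb C}\ker D_F\leq2^{\lfloor n/2\rfloor+1}\operatorname{rank}_{\mathbb C}(F)\,\mindex(M).
\]
\end{thm}

\begin{proof}
Let $V=|A|^2+Ric^{\cN}(N,N)$, which does not vanish identically because $M$ is unstable. Since $R^{\cN}\geq Ric^{\cN}(N,N)$, the Gauss equation gives
\[
R^M=R^{\cN}-2Ric^{\cN}(N,N)-|A|^2\geq-V .
\]
By the Lichnerowicz formula, $\int_M|\nabla s|^2\leq\frac14\int_MV|s|^2$ for $s\in\ker D_F$. Apply Proposition \ref{prop:kato} to the underlying real bundle, with $\gamma=1/4$ and $\delta=1$.
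\end{proof}

\section{Immersions in positive Ricci curvature}

This section proves Theorem B. We first find a totally geodesic hypersurface of positive scalar curvature whose fundamental group has a free quotient. Positivity of the scalar curvature then allows us to make its Jacobi potential as small as we wish. Finally, we pass to covers with a uniform spectral gap.

\subsection{A totally geodesic hypersurface}

\begin{prop}\label{prop:base}
For every $n\geq3$ there is a closed manifold $(\cN^{n+1},g)$ of positive Ricci curvature containing a closed, connected, embedded, two-sided, totally geodesic hypersurface $M^n$ with the following properties.
\begin{enumerate}
\item[a)] The scalar curvature $R^M$ is positive.
\item[b)] There is a continuous map from $M$ to a three-holed sphere $P$ that has a continuous section.
\end{enumerate}
\end{prop}

\begin{proof}
We perform an explicit version of the surgery in \cite{SY}. Set $p=n-2$, $\alpha=2/(p+1)$ and $\rho_*=1/2$, and define
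\[
U(\rho)=1-\frac{\rho^2}{p+2}-\frac{p+1}{p+2}\,\rho_*^{2+\alpha}\rho^{-\alpha}.
\]
Then $U'>0$ on $(0,\rho_*)$, $U'(\rho_*)=0$ and $U(\rho_*)=1-\rho_*^2$. Moreover, $U$ has exactly one zero $\rho_0$ in $(0,\rho_*)$. Let $h$ solve
\[
h''=\tfrac12U'(h),\qquad h(0)=\rho_0,\qquad h'(0)=0 .
\]
Then $h'^2=U(h)$, and $h$ increases until it reaches $\rho_*$ at some $r=r_*$. Put $f=2h'/U'(\rho_0)$. Since $h$ is even, $f$ is odd and $f'(0)=1$, the metric
\[
dr^2+f(r)^2g_{S^p}+h(r)^2g_{S^2},\qquad0\leq r\leq r_*,
\]
is smooth on $D^{p+1}\times S^2$. We call this manifold a \emph{cap}. For $p=1$ it is a piece of the Riemannian Schwarzschild--de Sitter space.

The Ricci eigenvalues of a cap in the radial, $S^p$ and $S^2$ directions are
\begin{align*}
Ric_r&=-p\frac{f''}{f}-2\frac{h''}{h},\\
Ric_f&=-\frac{f''}{f}+(p-1)\frac{1-f'^2}{f^2}-2\frac{f'h'}{fh},\\
Ric_h&=-\frac{h''}{h}+\frac{1-h'^2}{h^2}-p\frac{f'h'}{fh}.
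\end{align*}
With $m=(\rho_*/h)^{2+\alpha}$, we have
\[
\frac{h''}{h}=\frac{f'h'}{fh}=\frac{m-1}{p+2},\qquad-\frac{f''}{f}=\frac{1+(1+\alpha)m}{p+2},\qquad\frac{1-h'^2}{h^2}=\frac{1+(p+1)m}{p+2}.
\]
Therefore
\[
Ric_h=1,\qquad Ric_r=1+\frac{p(1+\alpha)-2}{p+2}\,m\geq1 .
\]
Since $-f''/f$ is non-increasing and $f'\geq0$,
\[
1-f'(r)^2=\int_0^r\Big(-\frac{f''}{f}\Big)\,2ff'\geq-f''(r)f(r),
\]
and hence $Ric_f\geq Ric_r\geq1$.

In the unit sphere $S^3$, choose three disjoint balls $B_1,B_2,B_3$ of radius $\pi/6$, centred on an equatorial two-sphere. Let $\tau$ be the reflection across this equator. Attach three caps to the Riemannian product
\[
S^p(f(r_*))\times\Big(S^3\setminus\bigcup_iB_i\Big).
\]
Because $f'(r_*)=0$, $h(r_*)=\sin(\pi/6)$ and $h'(r_*)=\cos(\pi/6)$, the result is a closed manifold $\cN^{n+1}$ with a piecewise smooth metric of class $C^1$.

The map $\tau$ extends to an isometry that acts on each cap by a reflection of $S^2$. Its fixed set $M$ is a connected separating hypersurface. It consists of three copies of $D^{p+1}\times S^1$, attached to the product of $S^p$ with a three-holed sphere. Forgetting the $S^p$ coordinate maps $M$ onto a three-holed sphere $P$, and fixing a point of $S^p$ gives a section. This proves b).

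On the caps,
\[
R^M=R^{\cN}-2Ric_h=Ric_r+p\,Ric_f>0,
\]
and on the product part $R^M=2+p(p-1)f(r_*)^{-2}>0$.

If $p\geq2$, the Ricci curvature is positive on every piece. If $p=1$, the metric has the form $g_B+f^2d\theta^2$ over a three-dimensional base $B$. Its Ricci tensor is $Ric^B-\nabla^2f/f$ horizontally and $-\Delta f/f$ vertically, and it degenerates only in the vertical direction of the product part. Choose a $\tau$-invariant function $\phi$ with $\Delta\phi=-1$ on $S^3\setminus\bigcup_iB_i$. Extend it smoothly and invariantly into the caps so that it vanishes near $r=0$, and replace $f$ by $f+\varepsilon\phi$. For small $\varepsilon>0$, both $Ric^{\cN}$ and $R^M$ are positive on every piece.

It remains to smooth the metric, which we do as in \cite{Per}. Near each seam it has the form $dr^2+g_r$. We mollify $g_r$ in the variable $r$, and interpolate with the original metric at a fixed distance from the seam. All derivatives of order at most two other than $\partial_r^2g_r$ converge uniformly, and both $Ric^{\cN}$ and $R^M$ are affine in $\partial_r^2g_r$. Up to an error tending to zero, the new curvatures are thus averages of nearby values of the old ones, and so they remain positive. The smoothed metric is $\tau$-invariant, so $M$ is totally geodesic.
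\end{proof}

\subsection{Lowering the Jacobi potential}
The next statement is an instance of the local flexibility principle of \cite{BH}. We include a direct proof.

\begin{prop}\label{prop:lower}
Let $(\cN^{n+1},g)$ and $M^n$ be as in Proposition \ref{prop:base}. For every $\varepsilon>0$ there is a metric of positive Ricci curvature on $\cN$ that induces the same metric on $M$, makes $M$ totally geodesic, and satisfies $Ric^{\cN}(N,N)\equiv\varepsilon$ along $M$.
\end{prop}

\begin{proof}
In Fermi coordinates about $M$ we have $g=dt^2+g_t$, where
\[
g_t=g_M-t^2S+O(t^3),\qquad S=Rm^{\cN}(\cdot,N,\cdot,N).
\]
Along $M$ the Ricci tensor is block diagonal, with normal entry $\operatorname{tr}S$ and tangential block $Ric^M+S$. Denote this tensor by $\mathcal R(S)$. It is affine in $S$ and positive definite. Set
\[
S'=\frac{R^M+\varepsilon}{n}\,g_M-Ric^M .
\]
Then $\operatorname{tr}S'=\varepsilon$, and $\mathcal R(S')$ is positive definite because $R^M>0$.

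Given $\eta>0$, choose a logarithmic cutoff $\chi:\R\to[0,1]$ that equals one near $0$, is supported in $(-\eta,\eta)$ and satisfies $|t\chi'|+|t^2\chi''|\leq\eta$. Replace $g_t$ by
\[
g_t-t^2\chi(t)\,(S'-S).
\]
This changes $\partial_t^2g_t$ by $-2\chi\,(S'-S)+O(\eta)$. It changes the metric and all its other derivatives of order at most two by $O(\eta)$. Hence, for $|t|<\eta$, the new Ricci tensor equals
\[
(1-\chi)\,\mathcal R(S)+\chi\,\mathcal R(S')+O(\eta),
\]
which is positive definite when $\eta$ is small. Along $M$ the one-jet of the metric is unchanged and the Ricci tensor equals $\mathcal R(S')$.
\end{proof}

\subsection{Expanding covers}
We use two classical facts.
\begin{itemize}
\item The free group on two generators has normal subgroups $\Gamma_j$ of finite index $d_j\to\infty$ whose quotient Cayley graphs have Cheeger constants bounded away from zero. One may take congruence subgroups of a free subgroup of finite index in $SL_2(\mathbb Z)$; see \cite[Chapter 4]{Lub}.
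\item Consider a family of finite regular covers of a closed Riemannian manifold, and the Cayley graphs of their deck groups with respect to a fixed finite generating set of the fundamental group. If the Cheeger constants of these graphs are bounded away from zero, then so are the first non-zero Laplace eigenvalues of the covers \cite{Bro}.
\end{itemize}

\begin{proof}[Proof of Theorem B]
Let $\cN$, $M$ and $P$ be as in Proposition \ref{prop:base}. The group $\pi_1(P)$ is free of rank two, and $\pi_1(M)\to\pi_1(P)$ is onto by b). Let $P_j\to P$ be the cover corresponding to $\Gamma_j$, and let $M_j\to M$ be its pull-back. Then $M_j$ is connected and $M_j\to P_j$ has a section, so
\[
b_1(M_j)\geq b_1(P_j)=d_j+1 .
\]
Choose a generating set of $\pi_1(M)$ containing lifts of the two free generators. The two facts above give $c>0$ such that the first non-zero Laplace eigenvalue of every $M_j$ is at least $c$. This constant depends only on the induced metric of $M$ and on the chosen covers.

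Now apply Proposition \ref{prop:lower} with $\varepsilon=c/2$. In the resulting fixed metric of positive Ricci curvature, each composition $M_j\to M\subset\cN$ is a two-sided totally geodesic immersion with Jacobi operator $\Delta+c/2$. Its Morse index is one and its nullity is zero.
\end{proof}

\appendix
\section{The borderline case}

The term $\mathcal A$ in \eqref{eq:squares} vanishes when $A$ is supported on a two-plane and $T$ is a multiple of the projection onto that plane. The following lemma shows that it is positive as soon as $A$ has rank at least three and $T\neq0$.

\begin{lemm}\label{lem:third}
There is $c_n\in(0,1]$ such that $\mathcal A\geq c_n\,k_3^2\sum_m\sigma_m^2$ for every trace-free symmetric matrix $A$ and all $\sigma_1,\dots,\sigma_n\geq0$.
\end{lemm}

\begin{proof}
We may assume that $n\geq3$ and $1=\sigma_1\geq\sigma_2\geq\dots\geq\sigma_n$. Put $\varepsilon=\mathcal A^{1/2}$, and let $l\geq3$.

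Consider first the coefficient of $A_{kl}^2$ in \eqref{eq:squares}, for $k<l$. It is at least $2$ if $k\geq2$, and at least $(1-\sigma_l)^2+2\sigma_l^2\geq2/3$ if $k=1$. Hence $|A_{kl}|\leq2\varepsilon$.

For the diagonal entries we have
\[
|A_{mm}+\sigma_mA_{11}|\leq\varepsilon\quad(m\geq2),\qquad|\sigma_2A_{ll}+\sigma_lA_{22}|\leq\varepsilon .
\]
Combining these inequalities gives $2\sigma_2\sigma_l|A_{11}|\leq3\varepsilon$. Summing the first of them over $m$ and using $\operatorname{tr}A=0$ gives
\[
|A_{11}|\,\Big|1-\sum_{m\geq2}\sigma_m\Big|\leq(n-1)\varepsilon .
\]
If $\sigma_2\leq1/(2n)$, the last inequality shows that $|A_{11}|\leq2n\varepsilon$. Otherwise the previous one shows that $\sigma_l|A_{11}|\leq3n\varepsilon$. In both cases $|A_{ll}|\leq(3n+1)\varepsilon$.

Thus $A$ lies within distance $C(n)\varepsilon$ of its upper left $2\times2$ block, which has rank at most two. It follows that $|k_3|\leq C(n)\varepsilon$. Since $\sum_m\sigma_m^2\leq n$, the lemma is proved.
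\end{proof}

\begin{rmk}
The endpoint cannot be recovered from Proposition \ref{prop:kato} by a limiting argument. Consider $\mathbb{CP}^m$ with holomorphic sectional curvature $4$. The holomorphic sections of $\mathcal O(1)$ form a space of real dimension $2m+2$ and satisfy $\nabla^*\nabla s=2m\,s$, while the first non-zero Laplace eigenvalue is $4(m+1)$. With $V=2m$ and $\gamma=1$ we therefore have $\ind(2V)=1$, although $\dim\mathcal V/r=m+1$. So the factor two in that proposition is optimal, and no bound depending only on the rank holds at $\delta=2\gamma$. For surfaces, the analogous threshold is crossed in \cite{Can} by means of the Riemann--Roch theorem. We do not know a substitute for that step when $n\geq3$.
\end{rmk}

\end{document}
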